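\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hb}{\overline{\mathcal{H}}^{\gamma}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\supp}{\mathrm{supp}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{definit}[theo]{Definition}

\title{On the elements of infinite energy in the spectral completion of the group of Hamiltonian maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
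Humili\`ere introduced the completion of the group of Hamiltonian diffeomorphisms for Viterbo's distance. The limits of sequences that are bounded for Hofer's distance form a normal subgroup of this completion, which contains the time-one maps of all continuous Hamiltonians. For coefficients in a finite field, we prove that this subgroup is meagre on $\R^{2n}$, $n\geq3$, and on a class of closed manifolds that includes the tori of dimension at least $10$.

In particular, a generic element of the completion is generated by no continuous Hamiltonian, and for these closed manifolds the completion is not a simple group. The obstruction comes from spectral norms with coefficients in $\Z/p^j$. They all define the same completion, and they are all bounded by Hofer's norm.
\end{abstract}

\section{Introduction.}

Let $\HH$ be the group of diffeomorphisms $\phi_H$ of $\R^{2n}$ generated by compactly supported Hamiltonians $H$. It carries two bi-invariant distances: Hofer's distance $d_H$ \cite{HZ} and Viterbo's distance $\gamma\leq d_H$ \cite{V1}. The second one depends on a field of coefficients. Throughout the paper \emph{this field is $\F_p$, for an arbitrary prime $p$}; the case $p=2$ is the usual one. We use the same letters for the distances and for the associated norms, and we denote by $\Hb$ the completion of $(\HH,\gamma)$, which is a group. If $M$ is a closed connected symplectic manifold such that $\omega$ and $c_1$ vanish on $\pi_2(M)$, the groups $\HH(M)$ and $\Hb(M)$ are defined likewise, with Schwarz's distance \cite{Sc}.

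\medskip
The group $\Hb$ was introduced in \cite{Hu}, with two aims: to describe its elements concretely, and to compare it with the completion for $d_H$. It has since become a standard tool, see \cite{V2,GV,AI2,HJL} and the lecture notes \cite{BM}. The elements exhibited in \cite{Hu} are the time-one maps of continuous Hamiltonians and of certain Hamiltonians with singularities. All of them have the following property.

\begin{definit}
An element of $\Hb$, or of $\Hb(M)$, has \textnormal{finite energy} if it is the $\gamma$-limit of a sequence of Hamiltonian diffeomorphisms which is bounded for $d_H$. These elements form a normal subgroup, denoted by $\mathcal F$, or $\mathcal F(M)$.
\end{definit}

This is modelled on the group of finite energy homeomorphisms of Cristofaro-Gardiner, Humili\`ere and Seyfaddini. By showing that their group is proper, they solved the simplicity conjecture for the disc \cite{CGHS}. With it they solved, in dimension two, the question of Oh and M\"uller on Hamiltonian homeomorphisms which is recalled in \cite{Hu}.

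We ask whether every element of the completion has finite energy. It is not enough to find maps with small spectral norm and large Hofer norm, such as those of Ostrover \cite{Os} on closed manifolds: one has to rule out \emph{all} approximating sequences. Here are our answers.

\begin{theo}\label{th1}
If $n\geq3$, the subgroup $\mathcal F$ is meagre in $\Hb$. In particular, the natural map from the completion of $(\HH,d_H)$ to $\Hb$ is not onto, and its image lies in a proper normal subgroup.
\end{theo}

\begin{theo}\label{th2}
Let $M$ be as above, of dimension at least $10$. Suppose that $M$ contains a closed connected spin Lagrangian submanifold whose fundamental group injects into $\pi_1(M)$. Then $\mathcal F(M)$ is meagre in $\Hb(M)$. In particular, the group $\Hb(M)$ is not simple.
\end{theo}

Theorem \ref{th2} applies to the standard torus $\mathbb T^{2n}$ and to any product of $n$ closed surfaces of positive genus, for $n\geq5$.

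Both results rest on a sequence of invariants of the elements of the completion. On $\R^{2n}$ we determine how fast this sequence can grow.

\begin{theo}\label{th3}
There exist conjugation invariant norms $d_1\leq d_2\leq\cdots$ on $\Hb$ such that
$$\tfrac12\gamma\leq d_j\leq(2j-1)\gamma\ \text{ on }\Hb,\qquad d_j\leq d_H\ \text{ on }\HH .$$
Every $g\in\Hb$ satisfies $d_j(g)=o(j)$. If $n\geq3$, the sets
$$\mathcal N_\theta=\{g\in\Hb\,|\,d_j(g)=O(j^\theta)\},\qquad 0\leq\theta<1,$$
form a strictly increasing family of proper normal subgroups, all containing $\mathcal F$.
\end{theo}

The norm $d_j$ is a spectral norm with coefficients in $\Z/p^j$. Since this ring is a nilpotent extension of $\F_p$, the norm $d_j$ is continuous for $\gamma$, with a constant that grows with $j$. Its bound by Hofer's norm does not depend on $j$. On $\R^{2n}$, we show that the constant really grows, by means of commutators built from the nested solid tori which define the $p$-adic solenoid.

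\medskip
It is known that spectral invariants depend on the coefficients: see Wei \cite{We} for minimax values, and Kawamoto and Shelukhin \cite{KwS} for spectral norms over the integers. The continuity of $d_j$ combines a Bockstein argument with the inequality of Kislev and Shelukhin between barcodes and spectral norm \cite{KiS}. The microlocal projectors used in Section \ref{exemple} come from \cite{Ta,GS,Ch}. For closed manifolds, the examples are provided by the prime-localized Weinstein domains of Lazarev and Sylvan \cite{LS}, which go back to Abouzaid and Seidel \cite{AS}.

Our method says nothing about coefficients of characteristic zero, nor about dimensions $2$ and $4$.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{invariants} recalls the sheaf quantization of Hamiltonian maps and defines the norms $d_j$. Section \ref{exemple} constructs the commutators. Theorems \ref{th1} and \ref{th3} are deduced in Section \ref{completions}, and Theorem \ref{th2} is proved in Section \ref{closed}. The inequalities between the norms are established in the Appendix.

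\section{Symplectic invariants.}\label{invariants}

We write $X=\R^n$ and $(x,\xi)$ for the coordinates on $T^*X=\R^{2n}$. Hamilton's equations are $\dot x=\partial_\xi H$, $\dot\xi=-\partial_xH$. The choice of sign has no effect on $\gamma$ or $d_H$.

\subsection{Kernels and interleavings.}

We refer to \cite{KS,Ta,GS} for this subsection. We work in derived $\infty$-categories, so that homotopy pushouts are available.

For a manifold $Y$, Tamarkin's category $\TT(Y)$ consists of the complexes $F$ of sheaves of abelian groups on $Y\times\R$ which are unchanged by convolution with $\Z_{[0,\infty)}$ in the variable $t\in\R$. It contains $\Z_{\{t\geq g\}}$ for every continuous function $g$ on $Y$. Translation in $t$ gives functors $T_c$, and for $c\geq0$ there is a natural morphism $\tau_c:F\to T_cF$. On stalks, it is a map $F_{(y,t)}\to F_{(y,t-c)}$.

The \emph{reduced microsupport} $\RS(F)\subset T^*Y$ is the closure of the set of points $(y,\zeta/\nu)$, where $(y,t;\zeta,\nu)$ lies in the microsupport of $F$ and $\nu>0$. For smooth $g$, the reduced microsupport of $\Z_{\{t\geq g\}}$ is the graph of $-dg$.

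A \emph{kernel} is an object of $\TT(X\times X)$. Kernels are composed by convolution in $t$ and direct image with proper supports in the middle variable, and we write the composition as a product. For instance, the stalk of $\Z_{\{t\geq g\}}\Z_{\{t\geq g'\}}$ at $(x,y,t)$ is
\begin{equation}\label{compo}
R\Gamma_c\big(\{z\in X\,|\,g(x,z)+g'(z,y)\leq t\};\Z\big).
\end{equation}
The unit is $\one=\Z_{\{x=y,\,t\geq0\}}$. An object $F$ of $\TT(X)$ can be used as a column, in products $KF$, or as a row $F^{\top}$, in products $F^{\top}K$.

Let $R$ be a commutative ring and write $F_R=F\otimes^LR$. This operation commutes with products. We say that $F$ and $G$ are \emph{$c$-interleaved over $R$} if there are $R$-linear morphisms $\alpha:F_R\to T_cG_R$ and $\beta:G_R\to T_cF_R$ whose two composites are $\tau_{2c}$. The \emph{torsion order} of $F$ is
$$e(F)=\inf\{c\geq0\,|\,\tau_c\text{ vanishes on }F_{\F_p}\}.$$
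Interleavings can be composed, and their constants add. They are preserved by products with any kernel, row or column, and by extension of scalars. Similarly $e(KFK')\leq e(F)$.

\begin{lem}\label{formel}
a) If $F$ and $G$ are $c$-interleaved over $\F_p$, then $e(F)\leq e(G)+2c$.

b) If the cone of a morphism $u:F\to G$ has torsion order less than $c$, then $F$ and $G$ are $2c$-interleaved over $\F_p$.
\end{lem}

\noindent\textit{Proof.} We work over $\F_p$ and omit the translations. For a), note that $\tau_{2c+a}=\beta\tau_a\alpha$. For b), the vanishing of $\tau_c$ on the cone gives $v,w:G\to T_cF$ such that $uv=\tau_c$ and $wu=\tau_c$. Then $\tau_cv=wuv=\tau_cw$. Hence $\alpha=\tau_{2c}u$ and $\beta=\tau_cv$ form an interleaving.$\quad\Box$

\subsection{Quantization of Hamiltonian maps.}

For a smooth function $f$ on $X$, we set
$$M_f=\Z_{\{x=y,\ t\geq f(x)\}},\qquad \Sigma_f(x,\xi)=(x,\xi-df(x)).$$
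Then $M_fM_g=M_{f+g}$ and $\RS(M_fF)=\Sigma_f(\RS(F))$. The next statement collects known facts. Points a) to c) follow from the theorem of Guillermou, Kashiwara and Schapira and its microsupport estimates, which hold over $\Z$. Point d) is the energy estimate of \cite{AI1}, which follows from the same estimates.

\begin{theo}[\cite{GKS,GS,AI1,AI2,GV}]\label{quant}
Every $\phi\in\HH$ determines a kernel $K_\phi$, up to isomorphism, with the following properties.

\smallskip
a) $K_{Id}=\one$, $K_{\phi\psi}\simeq K_\phi K_\psi$, $\RS(K_\phi F)=\phi(\RS(F))$, and
$$M_fK_\phi M_{-f}\simeq K_{\Sigma_f\phi\Sigma_f^{-1}}.$$

b) If an autonomous $H$ equals a constant $c$ near $\RS(F)$, then $K_{\phi_H}F\simeq T_cF$.

\smallskip
c) If $H\geq0$ is autonomous, there is a morphism $\one\to K_{\phi_H}$ whose cone $J_H$ satisfies $J_HF=0$ whenever $\RS(F)\cap\supp\,H=\emptyset$.

\smallskip
Points b) and c) also hold for rows, with $\RS(F)$ replaced by its image under $\xi\mapsto-\xi$.

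\smallskip
d) $K_\phi$ and $\one$ are $c$-interleaved over $\Z$ for every $c>d_H(\phi)$.

\smallskip
e) The infimum of the numbers $c$ such that $K_\phi$ and $\one$ are $c$-interleaved over $\F_p$ is $\max(c_+(\phi),-c_-(\phi))$. Here $c_-\leq0\leq c_+$ are Viterbo's invariants, so that $\gamma=c_+-c_-$.
\end{theo}

\noindent\textit{Remark.} Point e) is the usual dictionary between sheaves and generating functions. Let $S$ be a generating function quadratic at infinity for the graph of $\phi$, normalized at infinity as in \cite{V1}. Up to signs and a shift in degree, $K_\phi$ is the direct image of the constant sheaf on the epigraph of $\langle\xi,x-y\rangle+S(\frac{x+y}2,\xi,\cdot)$. After restriction to $x=y$, the groups $\Hom(K_\phi,T_c\one)$ are computed by the sublevels of $S$. The canonical class appears at $c=c_+(\phi)$, and for $\phi^{-1}$ it appears at $c=-c_-(\phi)$.

\subsection{Norms derived from $\gamma$.}

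\begin{definit}
For $j\geq1$ and $\phi\in\HH$, let $d_j(\phi)$ be the infimum of the numbers $c$ such that $K_\phi$ and $\one$ are $c$-interleaved over $\Z/p^j$.
\end{definit}

The kernels $K_\phi$ are invertible, so $d_j$ is subadditive, symmetric and invariant under conjugation. Conjugation by the homothety of ratio $\sqrt\eps$ multiplies $d_j$ and $d_H$ by $\eps$.

\begin{prop}\label{ineg}
On $\HH$ we have
$$d_1\leq\gamma\leq2d_1,\qquad d_j\leq d_{j+1}\leq d_H,\qquad d_j\leq(2j-1)\,d_1.$$
\end{prop}

The first two groups of inequalities follow from Theorem \ref{quant} by extension of scalars. The last one is proved in Appendix \ref{appA}.

\section{The main example.}\label{exemple}

In this section we show that the growth in $j$ allowed by Proposition \ref{ineg} does occur.

\begin{theo}\label{ex}
Let $n\geq3$. For every integer $m\geq1$ there exists $\phi_m\in\HH$ such that
$$d_1(\phi_m)\leq12,\qquad d_H(\phi_m)\leq2m+2,\qquad d_j(\phi_m)\geq\frac{j-1}2\ \text{ for }j\leq m+1.$$
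\end{theo}

\subsection{A sufficient condition for two maps to almost commute.}

We say that a smooth function $f$ on $X$ is \emph{linear at infinity} if it equals $x_1$ outside a compact set, or $-x_1$ outside a compact set. We denote by $W(f)\in\TT(\mathrm{point})$ the direct image with proper supports of $\Z_{\{t\geq f\}}$. Its stalk at $t$ is $R\Gamma_c(\{f\leq t\};\Z)$, and the maps $\tau_c$ are the restrictions.

A closed half-space has no cohomology with compact supports. Hence $W(f)_t=0$ if $t$ is smaller than all the critical values of $f$.

For $\delta>0$, we consider the kernel $\Pi=\Z_{\{t\geq\delta|x-y|\}}$.

\begin{lem}\label{proj}
If $H\geq0$ is autonomous, with compact support in $\{|\xi|<\delta\}$, then $J_H\simeq J_H\Pi\simeq\Pi J_H$.
\end{lem}

\noindent\textit{Proof.} The kernel of the restriction $\Pi\to\one$ is $\Theta=\Z_{\{x\neq y,\ t\geq\delta|x-y|\}}$. Fix $y$, and let $\Theta_y\in\TT(X)$ be the corresponding restriction. We claim that $\RS(\Theta_y)\subset\{|\xi|\geq\delta\}$.

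Along the lateral boundary of the cone $\{t\geq\delta|x-y|\}$ we get $|\xi|=\delta$. Along the open axis we only get covectors with $\nu=0$. At the vertex, the microsupport of a conic sheaf is the support of its Fourier--Sato transform \cite[Prop.~5.5.5]{KS}. The transforms of the cone and of its axis are the constant sheaves on the open sets $\{|\zeta|<\delta\nu\}$ and $\{\nu>0\}$, and the restriction morphism is an isomorphism over the first set. This proves the claim.

By Theorem \ref{quant} c), we have $J_H\Theta_y=0$ for every $y$, so $J_H\Theta=0$. The statement for rows gives $\Theta J_H=0$.$\quad\Box$

\begin{lem}\label{sandwich}
Let $f$ be linear at infinity and let $\eta>0$. For $\delta$ small enough,
$$e(\Pi M_f\Pi)\leq e(W(f))+\eta.$$
\end{lem}

\noindent\textit{Proof.} Choose a function $f_1\geq f$, equal to $f$ outside a ball $\{|x|\leq r\}$, such that $|\partial f_1/\partial x_1|\geq3/4$ everywhere. It suffices to add to $\pm x_1$ a high bump function with small slope. If $\delta<1/4$, the sublevels of
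$$z\mapsto\delta|x-z|+f_1(z)+\delta|z-y|$$
are homeomorphic to closed half-spaces. By (\ref{compo}), $\Pi M_{f_1}\Pi=0$. Also $W(f_1)=0$.

Let $S=\Z_{\{x=y,\ f\leq t<f_1\}}$ be the kernel of $M_f\to M_{f_1}$. By the above, $\Pi M_f\Pi\simeq\Pi S\Pi$, and the direct image of $S$ on the $t$-axis is $W(f)$.

Now $S$ is supported over $\{|z|\leq r\}$, where $\delta|x-z|$ differs from $\delta|x|$ by at most $\delta r$. We may replace $\delta|x-z|$ by $\delta|x|$ in the left factor $\Pi$, and $\delta|z-y|$ by $\delta|y|$ in the right one. The restriction morphisms between the epigraphs then show that $\Pi S\Pi$ is $2\delta r$-interleaved with
$$C\,W(f)\,C^{\top},\qquad\text{where }C=\Z_{\{t\geq\delta|x|\}}.$$
Lemma \ref{formel} a) gives $e(\Pi M_f\Pi)\leq e(W(f))+4\delta r$.$\quad\Box$

\begin{prop}\label{commut}
Let $f$ be linear at infinity, and let $c$ be larger than $e(W(f))$ and $e(W(-f))$. The following holds for $\delta$ small enough. If $A,B\geq0$ are autonomous Hamiltonians with compact support in $\{|\xi|<\delta\}$, then the maps $\psi=\phi_A$ and $\chi=\Sigma_f\phi_B\Sigma_f^{-1}$ satisfy
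$$d_1(\psi\chi\psi^{-1}\chi^{-1})\leq4c.$$
\end{prop}

\noindent\textit{Proof.} Theorem \ref{quant} gives morphisms $\one\to K_\psi$ and $\one\to K_\chi$, whose cones are $J=J_A$ and $J'=M_fJ_BM_{-f}$. By Lemma \ref{proj},
$$JJ'\simeq J_A\,(\Pi M_f\Pi)\,J_BM_{-f},\qquad J'J\simeq M_fJ_B\,(\Pi M_{-f}\Pi)\,J_A.$$
By Lemma \ref{sandwich}, both have torsion order less than $c$ when $\delta$ is small. The bound on $\delta$ depends only on $f$ and $c$.

Let $N$ be the homotopy pushout of $K_\psi\leftarrow\one\to K_\chi$. The product of the two morphisms is a square with vertices $\one$, $K_\psi$, $K_\chi$ and $K_\psi K_\chi$. Its total cone is $JJ'$, so we get a morphism $N\to K_\psi K_\chi$ with cone $JJ'$. In the same way we get $N\to K_\chi K_\psi$ with cone $J'J$. By Lemma \ref{formel} b), $K_{\psi\chi}$ and $K_{\chi\psi}$ are $4c$-interleaved over $\F_p$.$\quad\Box$

\medskip
\noindent\textit{Remark.} The bound does not depend on the size of $A$ and $B$. Modulo $p$, the two maps behave almost as if their supports were disjoint.

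\subsection{A function whose sublevels follow a solenoid.}

\begin{lem}\label{solenoide}
Let $n\geq3$ and $m\geq1$. There exists a Morse function $f$ on $X$, equal to $x_1$ outside a compact set, such that:
\begin{description}
\item[(i)] its critical values lie in $(-1,m+1)$;
\item[(ii)] for every ring $R$ and every integer $0\leq i\leq m$, we have $H^1_c(\{f\leq i\};R)\simeq R$, and the restriction from one of these levels to the previous one is multiplication by $p$;
\item[(iii)] $e(W(f))\leq2$ and $e(W(-f))\leq2$.
\end{description}
\end{lem}

\noindent\textit{Proof.} In $\R^3$, choose solid tori $V_0,\dots,V_m$ such that $V_i$ lies in the interior of $V_{i+1}$ and is a thin neighbourhood of a closed curve winding $p$ times around $V_{i+1}$. If $n>3$, multiply them by increasing discs of dimension $n-3$. We place all of them in the slab $\{m<x_1<m+1\}$.

Choose an embedded arc from the hyperplane $\{x_1=0\}$ to $\partial V_0$, contained in $\{x_1<m+1\}$. We take it parallel to the $x_1$-axis in $\{x_1\leq m\}$, and meeting each $\partial V_i$ exactly once, transversally. Let $N_0,\dots,N_m$ be thin tubes around this arc, each in the interior of the next. We set
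$$X_i=\{x_1\leq i\}\cup N_i\cup V_i\quad\text{for }0\leq i\leq m,$$
with rounded corners, and $X_i=\{x_1\leq i\}$ for all other integers $i$.

Each $X_i$ lies in the interior of $X_{i+1}$, and coincides with $\{x_1\leq i\}$ outside a compact set. So there is a Morse function $f$ for which every integer $i$ is a regular value, with $\{f\leq i\}=X_i$. We can take it equal to $x_1$ outside a compact subset of $\{-1<x_1<m+1\}$. This gives (i).

For $0\leq i\leq m$, the set $X_i$ is a half-space joined to $V_i$ by a $1$-handle. Hence $H^*_c(X_i)\simeq\widetilde H^*(V_i)$ and $\widetilde H_*(X_i)\simeq\widetilde H_*(V_i)$, compatibly with the inclusions. For the other values of $i$ these groups vanish. This gives (ii).

It also shows that $H^*_c(X_{i+1};\F_p)\to H_c^*(X_i;\F_p)$ is zero for every $i\in\Z$. Now $W(f)_{\F_p}$ is constructible with compact support, so it is a finite sum of shifts of sheaves $(\F_p)_{[a,b)}$. By the above, no such interval contains two consecutive integers. Hence $b-a\leq2$, and $e(W(f))\leq2$.

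Finally, Alexander duality gives $H^q_c(\{f\geq i\})\simeq\widetilde H_{n-q-1}(X_i)$, naturally in $i$. The maps between consecutive levels again vanish modulo $p$, so the same argument applies to $-f$.$\quad\Box$

\subsection{Proof of Theorem \ref{ex}.}

Let $f$ be given by Lemma \ref{solenoide}. Let $\delta<1/4$ be given by Proposition \ref{commut} for $c=3$, and set $s=m+1$.

\medskip
\noindent\textit{Construction.} Choose a compactly supported function $h\geq0$ on $X$ such that $|dh|\leq\delta/2$ and $h=s$ near the support of $f-x_1$. Set
$$E=\Z_{\{0\leq t<h(x)\}},\qquad Z=\supp\,h\times\{|\xi|\leq\delta/2\}.$$
The sheaf $E$ is the kernel of $\Z_{\{t\geq0\}}\to\Z_{\{t\geq h\}}$. Hence $\RS(E)$ lies in the compact set $Z$, which is symmetric under $\xi\mapsto-\xi$.

Let $A$ have compact support in $\{|\xi|<\delta\}$, with $0\leq A\leq s$ and $A=s$ near $Z$.

Let $e_1$ be the first basis vector. Choose $\lambda>0$ so large that the translate of $\supp\,h$ by $\lambda e_1$ misses the support of $f-x_1$. Set $B=\lambda(\delta-\xi_1)\kappa$, where $\kappa\geq0$ has compact support in $\{|\xi|<\delta\}$ and equals $1$ near all the translates of $Z$ by $(ue_1,0)$, $0\leq u\leq\lambda$. Then $B\geq0$, and $\phi_B^{-1}$ translates $Z$ by $(\lambda e_1,0)$. Therefore
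\begin{equation}\label{disjoint}
\Sigma_f\phi_B^{-1}(Z)\subset\{|\xi+e_1|\leq\delta/2\},\quad\text{which is disjoint from }\supp\,A.
\end{equation}
We define
$$\psi=\phi_A,\qquad\chi=\Sigma_f\phi_B\Sigma_f^{-1},\qquad\psi'=\chi\psi\chi^{-1},\qquad\phi_m=\psi\,\psi'^{-1}.$$
Proposition \ref{commut} gives $d_1(\phi_m)\leq12$. Moreover $d_H(\phi_m)\leq2d_H(\psi)\leq2s$.

\medskip
\noindent\textit{A test object.} Consider $I=E^{\top}M_fE\in\TT(\mathrm{point})$. Using the resolution of $E$ in both factors, we see that $I$ is the total fibre of a square with vertices
$$W(f),\quad W(f+h),\quad W(f+h),\quad W(f+2h).$$
The functions $f+h$ and $f+2h$ have the same critical points as $f$, because $h$ is constant near the support of $f-x_1$ and $2|dh|<1$. Their critical values are therefore larger than $s-1=m$. It follows that the morphism $I\to W(f)$ is an isomorphism on the stalks at all $t\leq m$. In particular $I_t=0$ for $t\leq-1$.

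Since $A=s$ near $Z$, Theorem \ref{quant} b) for rows gives
$$E^{\top}K_\psi M_fE\simeq T_sI.$$
On the other hand, $K_\chi^{-1}M_fE\simeq M_fK_{\phi_B}^{-1}E$. By (\ref{disjoint}), the reduced microsupport of this object misses $\supp\,A$, so it is fixed by $K_\psi$. Hence $K_{\psi'}M_fE\simeq M_fE$, and
$$E^{\top}K_{\psi'}M_fE\simeq I.$$

\noindent\textit{The lower bound.} Let $1\leq j\leq m+1$, $R=\Z/p^j$ and $c>d_j(\phi_m)$. The kernels $K_\psi$ and $K_{\psi'}$ are $c$-interleaved over $R$, hence so are $T_sI$ and $I$. Thus the map $\tau_{2c}$ on the stalk $(I_R)_{j-1}$ factors through $(I_R)_{j-1-c-s}$. This last stalk is zero, since $j-1-c-s\leq-1$.

If we had $2c\leq j-1$, the map $\tau_{j-1}:(I_R)_{j-1}\to(I_R)_0$ would vanish. But by Lemma \ref{solenoide} (ii), it induces on $H^1$ the multiplication by $p^{j-1}$ in $\Z/p^j$, which is not zero. Hence $2c>j-1$.$\quad\Box$

\section{Completions and elements of infinite energy.}\label{completions}

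\subsection{Elements of finite energy.}

Let us first check that $\mathcal F$ contains the concrete elements mentioned in the introduction.

\begin{prop}\label{fini}
The set $\mathcal F$ is a normal subgroup of $\Hb$. It contains the image of the completion of $(\HH,d_H)$. It also contains the limit of any $\gamma$-Cauchy sequence $(\phi_{H_k})$ such that the $H_k$ are uniformly bounded outside a fixed ball.
\end{prop}

\noindent\textit{Proof.} Suppose that $\phi_k\to\phi$ and $g_k\to g$ for $\gamma$. Then $g_k\phi_kg_k^{-1}\to g\phi g^{-1}$, because $\gamma$ is bi-invariant. Products and inverses pass to the limit in the same way. Since $d_H$ is a conjugation invariant norm, $\mathcal F$ is a normal subgroup. The second assertion holds because Cauchy sequences are bounded.

For the last one, write $H_k=H_k'+H_k''$, where $H_k'$ is uniformly bounded and $H_k''$ is supported in a fixed ball. The distance $d_H(\phi_{H_k},\phi_{H_k''})$ is at most the oscillation of $H_k'$. By Sikorav's inequality \cite[Section 5.6]{HZ}, $d_H(\phi_{H''_k})$ is bounded in terms of the ball alone.$\quad\Box$

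\medskip
Thus $\mathcal F$ contains the time-one maps of the continuous Hamiltonians vanishing at infinity, and those of the singular Hamiltonians of \cite{Hu}. It also contains the $C^0$-limits of Hamiltonian maps generated in a fixed ball.

\subsection{A criterion for infinite energy.}

We isolate the argument, since it will be used again for closed manifolds. Let $G$ be $\HH$ or $\HH(M)$.

\begin{lem}\label{baire}
Let $(n_j)$ be conjugation invariant norms on $G$ such that $n_j\leq d_H$ and $n_j\leq C_j\gamma$ for some constants $C_j$. Then they extend continuously to the completion of $(G,\gamma)$, and $\sup_jn_j$ is finite on the elements of finite energy.

Suppose moreover that for all $\eps,r>0$ there is $\phi\in G$ with $\gamma(\phi)\leq\eps$ and $\sup_jn_j(\phi)>r$. Then the elements of finite energy form a meagre subset of the completion. In particular they form a proper subgroup.
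\end{lem}

\noindent\textit{Proof.} Each $n_j$ is Lipschitz for $\gamma$, so it extends, and the extension is still subadditive, symmetric and invariant. If $\phi_k\to g$ and $d_H(\phi_k)\leq r$, then $n_j(g)=\lim_kn_j(\phi_k)\leq r$ for every $j$.

So it suffices to show that the closed set $F_r=\{g\,|\,\forall j,\ n_j(g)\leq r\}$ has empty interior. Let $g\in F_r$ and $\eps>0$. Choose $\phi$ such that $\gamma(\phi)\leq\eps$ and $n_j(\phi)>2r$ for some $j$. Then $g\phi$ is $\eps$-close to $g$, and $n_j(g\phi)>r$. The last assertion is Baire's theorem.$\quad\Box$

\medskip
\noindent\textit{Proof of Theorem \ref{th1}.} We apply Lemma \ref{baire} to the norms $d_j$, using Proposition \ref{ineg}. Let $\phi_{m,\eps}$ be the conjugate of $\phi_m$ by the homothety of ratio $\sqrt\eps$. By Theorem \ref{ex},
$$\gamma(\phi_{m,\eps})\leq24\eps,\qquad d_{m+1}(\phi_{m,\eps})\geq\eps m/2.$$
For fixed $\eps$, the second number tends to infinity with $m$. The last assertion of the theorem follows from Proposition \ref{fini}.$\quad\Box$

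\subsection{Examples with prescribed growth.}

\noindent\textit{Proof of Theorem \ref{th3}.} The inequalities of Proposition \ref{ineg} extend to $\Hb$ by continuity. For $g\in\Hb$ and any $\phi\in\HH$,
$$d_j(g)\leq d_H(\phi)+(2j-1)\gamma(g,\phi).$$
Since $\gamma(g,\phi)$ can be made arbitrarily small, $d_j(g)=o(j)$. Each $\mathcal N_\theta$ is a normal subgroup, and it contains $\mathcal F$ by Lemma \ref{baire}.

It remains to find, for each $\theta\in(0,1)$, an element of $\mathcal N_\theta$ which belongs to no $\mathcal N_{\theta'}$ with $\theta'<\theta$. For $m\geq2$, Theorem \ref{ex} and Proposition \ref{ineg} give
$$d_j(\phi_m)\leq24\min(j,m)\ \text{ for all }j,\qquad d_m(\phi_m)\geq m/4.$$
Let $a\geq2$ be an integer. Set $m_k=a^k$, $\eps_k=m_k^{\theta-1}$ and $g_k=\phi_{m_k,\eps_k}$. Since $\sum\eps_k<\infty$, the products $g_1\cdots g_k$ converge to an element $g\in\Hb$. Summing two geometric series, we get
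$$d_j(g)\leq24\sum_{m_k\leq j}m_k^\theta+24j\sum_{m_k>j}m_k^{\theta-1}=O(j^\theta).$$
In the other direction, the triangle inequality gives
$$d_{m_k}(g)\geq d_{m_k}(g_k)-\sum_{l\neq k}d_{m_k}(g_l)\geq m_k^\theta\left(\frac14-\frac{24}{a^\theta-1}-\frac{24}{a^{1-\theta}-1}\right).$$
For $a$ large enough, this is at least $m_k^\theta/8$ for every $k$.$\quad\Box$

\section{Application to closed manifolds.}\label{closed}

In this section $M$ is a closed connected symplectic manifold of dimension $2n$, and $\omega$ and $c_1$ vanish on $\pi_2(M)$.

\subsection{Spectral norms over a ring.}

For a nondegenerate Hamiltonian $H$, the Floer complex of contractible orbits is a free complex of finite rank over $\Z$, filtered by the action. For a commutative ring $R$, its homology is $H_*(M;R)$. We set
$$c_R(H)=\inf\{a\,|\,HF^{<a}_{2n}(H;R)\to H_{2n}(M;R)\text{ is onto}\}.$$
This number is $1$-Lipschitz for the uniform norm of $H$, whatever $R$ is, so it extends to all Hamiltonians. Let $\overline H$ generate the inverse isotopy, and set
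$$\gamma_R(\phi_H)=c_R(H)+c_R(\overline H).$$
By \cite{Sc}, this depends only on $\phi_H$. It is subadditive, symmetric, invariant under conjugation, and bounded by $d_H$. These properties come from the continuation maps, the pair-of-pants product and the action of Hamiltonian loops, which are all defined over $\Z$; see also \cite{KwS}.

We write $\gamma_j=\gamma_{\Z/p^j}$, so that $\gamma_1=\gamma$. The following analogue of Proposition \ref{ineg} is proved in Appendix \ref{appB}.

\begin{prop}\label{ineg2}
On $\HH(M)$ we have $\gamma\leq\gamma_j\leq(2j-1)\gamma$ and $\gamma_{\Q}\leq\sup_j\gamma_j$.
\end{prop}

\subsection{Proof of Theorem \ref{th2}.}

We use two known results. The first one concerns the wrapped Fukaya category $\mathcal W$, understood up to twisted complexes.

\begin{theo}[Lazarev--Sylvan, \cite{LS}]\label{LS}
Let $D$ be a Weinstein domain of dimension $2n\geq10$. Up to Weinstein homotopy, $D$ contains a Weinstein subdomain $Y$ such that the cobordism from $\partial Y$ to $\partial D$ is smoothly trivial and $\mathcal W(Y;\Z)\simeq\mathcal W(D;\Z)[1/p]$.
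\end{theo}

For a Liouville domain $Y$ and a field $k$, let $\mathrm{diam}_k(Y)$ be the supremum of the spectral norms over $k$ of the maps generated by Hamiltonians supported in the interior of $Y$. These norms are computed in the Liouville completion of $Y$.

\begin{theo}[\cite{BK,Ma,GT}]\label{diam}
a) $\mathrm{diam}_k(Y)$ is finite if and only if the symplectic cohomology $SH^*(Y;k)$ vanishes.

b) Let $Y\subset M$ be a Liouville domain of codimension $0$ such that $\pi_1(\partial Y)$ and $\pi_1(Y)$ inject into $\pi_1(M)$. For Hamiltonians supported in the interior of $Y$, the spectral norms computed in $M$ and in the Liouville completion of $Y$ coincide.
\end{theo}

\noindent\textit{Remark.} Theorem \ref{diam} is usually stated for $k=\F_2$. Its proof consists of confinement results for Floer trajectories, which do not involve the coefficients, and of linear algebra over a field. With coherent orientations it applies to any field. We use it for $\F_p$ and $\Q$.

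\medskip
Let $L\subset M$ be the Lagrangian submanifold of Theorem \ref{th2}, and let $D\subset M$ be a Weinstein neighbourhood of $L$ which is a disc bundle of $T^*L$. Since $n\geq3$, we have $\pi_1(\partial D)=\pi_1(D)=\pi_1(L)$, and this group injects into $\pi_1(M)$.

Let $Y$ be given by Theorem \ref{LS}. A Weinstein homotopy does not change the completion. So, after shrinking $Y$ by its Liouville flow, we may assume that $Y\subset D$. As the cobordism is smoothly trivial, $Y$ satisfies the hypothesis of Theorem \ref{diam} b).

We have $\mathcal W(Y;\F_p)=0$. The symplectic cohomology of a Weinstein domain is the Hochschild homology of its wrapped category \cite{CDGG}, so $SH^*(Y;\F_p)=0$. On the other hand $\mathcal W(Y;\Q)\simeq\mathcal W(D;\Q)$. This category is not zero, because the closed exact spin Lagrangian $L$ is a non-zero object. Its morphism groups are unital modules over $SH^*(Y;\Q)$, so $SH^*(Y;\Q)\neq0$. By Theorem \ref{diam} a),
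$$\mathrm{diam}_{\F_p}(Y)<\infty,\qquad\mathrm{diam}_{\Q}(Y)=\infty.$$

For $0<\lambda\leq1$, let $Y_\lambda\subset Y$ be the image of $Y$ under the Liouville flow at time $\log\lambda$. Its diameters are those of $Y$ multiplied by $\lambda$, and Theorem \ref{diam} b) applies to it.

Given $\eps,r>0$, choose $\lambda$ such that $\mathrm{diam}_{\F_p}(Y_\lambda)\leq\eps$. Then choose $H$ supported in the interior of $Y_\lambda$ such that $\gamma_\Q(\phi_H)>r$. In $M$ we have $\gamma(\phi_H)\leq\eps$, and $\sup_j\gamma_j(\phi_H)>r$ by Proposition \ref{ineg2}.

Lemma \ref{baire}, applied to the norms $\gamma_j$, shows that $\mathcal F(M)$ is meagre. It is a normal subgroup, by the argument of Proposition \ref{fini}, and it contains $\HH(M)$. Hence $\Hb(M)$ is not simple.$\quad\Box$

\medskip
\noindent\textit{Questions.} Does every element of the completion have finite energy when the coefficients are rational, or on $\R^2$ and $\R^4$? Over $\F_p$, is every element with $\sup_jd_j<\infty$ of finite energy? Is the conclusion of Theorem \ref{th2} true for all closed symplectic manifolds?

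\appendix
\section{Appendix: Proof of the inequalities.}

\subsection{The inequality between $d_j$ and $d_1$.}\label{appA}

We write $F_j$ for $F_{\Z/p^j}$. By adjunction, a $\Z/p^j$-linear morphism $\one_j\to G$ is the same as a $\Z$-linear morphism $\one\to G$. Since $X$ is contractible, for $a\geq0$ we have
\begin{equation}\label{End}
\Hom(\one,T_a\one_j)=\Z/p^j\cdot\tau_a,\qquad\Hom(\one,T_a\one_j[1])=0,
\end{equation}
where $\tau_a$ is a free generator.

Let $K=K_\phi$ and $c>d_1(\phi)$. Let $\alpha:\one_1\to T_cK_1$ and $\beta:K_1\to T_c\one_1$ be an interleaving. Set $a_j=(2j-1)c$.

We construct by induction morphisms $\alpha_j:\one\to T_{a_j}K_j$ which reduce to $\tau_{a_j-c}\,\alpha$ modulo $p$, starting with $\alpha_1=\alpha$. There is an exact triangle
$$K_1\longrightarrow K_{j+1}\longrightarrow K_j\longrightarrow K_1[1].$$
So the obstruction to lifting $\alpha_j$ is a class $o\in\Hom(\one,T_{a_j}K_1[1])$. By (\ref{End}), $\beta o=0$, hence $\tau_{2c}\,o=\alpha\beta o=0$. Therefore $\tau_{2c}\,\alpha_j$ lifts to $K_{j+1}$, and this lift is $\alpha_{j+1}$.

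We apply the same construction to $\phi^{-1}$ and multiply by $K$. This gives morphisms $\beta_j:K_j\to T_{a_j}\one_j$ which reduce to $\tau_{a_j-c}\,\beta$. By (\ref{End}), $\beta_j\alpha_j=u\,\tau_{2a_j}$ for some $u\in\Z/p^j$, and $u\equiv1$ modulo $p$. So $u$ is a unit. Dividing $\beta_j$ by $u$, we may assume $\beta_j\alpha_j=\tau_{2a_j}$.

Since $K$ is invertible, (\ref{End}) also gives $\alpha_j\beta_j=v\,\tau_{2a_j}$ for some $v\in\Z/p^j$. Computing $\beta_j\alpha_j\beta_j\alpha_j$ in two ways, we get $\tau_{4a_j}=v\,\tau_{4a_j}$ on $\one_j$, so $v=1$. Thus $K$ and $\one$ are $a_j$-interleaved over $\Z/p^j$.$\quad\Box$

\subsection{Proof of Proposition \ref{ineg2}.}\label{appB}

By continuity, we may assume that $H$ is nondegenerate. We write $c_j=c_{\Z/p^j}$. Reduction of coefficients gives $c_j\leq c_{j+1}$, hence $\gamma\leq\gamma_j$.

Let $b>\gamma(\phi_H)$. A class of $HF^{<a}_*(H;\F_p)$ which vanishes in $H_*(M;\F_p)$ already vanishes in $HF_*^{<a+b}(H;\F_p)$. This is the inequality of Kislev and Shelukhin \cite{KiS}. Indeed, multiply successively by classes representing $[M]$ for $\overline H$ and for $H$. This factors the map $HF^{<a}_*(H)\to HF_*^{<a+b}(H)$ through a filtered Floer group of the zero Hamiltonian, and such a group injects into $H_*(M)$.

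Now let $a>c_j(H)$, and let $z\in HF^{<a}_{2n}(H;\Z/p^j)$ represent $[M]$. Its Bockstein lies in $HF^{<a}_{2n-1}(H;\F_p)$. It vanishes in $H_*(M;\F_p)$, because $[M]$ is an integral class, so it vanishes at level $a+b$. At that level, $z$ lifts to a class with coefficients in $\Z/p^{j+1}$. The image of this lift is $u[M]$ with $u\equiv1$ modulo $p$, which is a generator. Hence
$$c_{j+1}(H)\leq c_j(H)+\gamma(\phi_H).$$
The same holds for $\overline H$. By induction, $\gamma_j\leq(2j-1)\gamma$.

Finally, let $a<c_\Q(H)$. The map $HF^{<a}_{2n}(H;\Z)\to H_{2n}(M;\Z)=\Z$ is then zero. By the universal coefficient theorem, the map
$$HF^{<a}_{2n}(H;\Z/p^j)\longrightarrow H_{2n}(M;\Z/p^j)=\Z/p^j$$
factors through $\mathrm{Tor}(HF^{<a}_{2n-1}(H;\Z),\Z/p^j)$. Since the Floer complex has finite rank, this group is annihilated by a power of $p$ which does not depend on $j$. So the map is not onto for large $j$, and $c_j(H)\geq a$.

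This proves $\lim_jc_j(H)\geq c_\Q(H)$. Adding the same inequality for $\overline H$ gives $\sup_j\gamma_j\geq\gamma_\Q$.$\quad\Box$

\end{document}
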